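\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\stw}{stw}

\title[Twin-Width is Exponentially Hard to Approximate]{Twin-Width is Exponentially\\ Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Twin-width measures how far a graph is from being a cograph. It changes by at most a constant factor under Seidel complementations, and permutation graphs form a minimal hereditary class on which it is unbounded. Its approximability is a central question of the theory.

We prove that, for every sufficiently large \emph{fixed} $d$, it is NP-hard to distinguish graphs of twin-width at most $d$ from graphs of twin-width more than $2^{d/4}$. We also prove that, unless $\mathrm P=\mathrm{NP}$, twin-width cannot be approximated in polynomial time within a factor $2^{\log^{1-\varepsilon}n}$. Both results hold for bipartite graphs, for tournaments and for ordered graphs. For ordered graphs, the exponential loss of the known approximation algorithm is therefore unavoidable.
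\end{abstract}

\maketitle

\section{Introduction}

A local operation on graphs often comes with a minor relation, a distinguished class and a decomposition. The model case is local complementation. Bouchet \cite{Bouchet} characterized circle graphs by forbidden vertex-minors. Oum \cite{Oum} showed that the operation preserves rank-width, and circle graphs are exactly the obstructions to bounded rank-width \cite{GKMW}. The decomposition is also effective: for fixed $d$, the algorithm of Oum and Seymour \cite{OS} finds in polynomial time a decomposition of width $3d+1$, or reports that the rank-width exceeds $d$.

Limouzy \cite{Limouzy} started a parallel theory. He introduced Seidel complementation, proved that it preserves cographs, and characterized permutation graphs by forbidden Seidel minors. He asked for a decomposition that this operation preserves.

A natural candidate appeared ten years later. The \emph{twin-width} of Bonnet, Kim, Thomass\'e and Watrigant \cite{BKTW} extends a width that Guillemot and Marx \cite{GM} defined for permutations. Cographs are the graphs of twin-width $0$. A hereditary class of permutation graphs has bounded twin-width exactly when it omits some permutation graph \cite{BKTW}. Finally, taking a Seidel minor increases twin-width by at most a constant factor.

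What is missing is a counterpart of the Oum--Seymour algorithm. The approximation of twin-width has been a main open problem of the area since \cite{BKTW}. For ordered graphs, Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e and Toru\'nczyk \cite{TWIV} gave an algorithm, polynomial for fixed $d$, that finds a contraction sequence of width $2^{d^{O(1)}}$ or reports that the twin-width exceeds $d$. Geniet and Thomass\'e \cite{GT} approximated the twin-width of tournaments within some function of the optimum. On the negative side, Berg\'e, Bonnet and D\'epr\'es \cite{BBD} proved that deciding twin-width at most $4$ is NP-complete. This excludes approximation ratios below $5/4$, and it is the strongest published bound that we know.

Our main result is that the loss must be exponential. For every fixed $k\geqslant 9$, it is NP-hard to distinguish
\[
\tww(G)\leqslant 3k+9 \qquad\text{from}\qquad \tww(G)\geqslant 2^k/k-1 .
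\]
Hence, unless $\mathrm P=\mathrm{NP}$, twin-width cannot be approximated within a linear, polynomial or subexponential function of the optimum. This remains true if the degree of the running time may depend arbitrarily on the optimum. The same construction excludes the ratio $2^{\log^{1-\varepsilon}n}$ on $n$-vertex graphs.

Three ideas are borrowed. As in \cite{BBD}, a contraction sequence evaluates a circuit, and the gadgets encoding the inputs cannot be disposed of before the output is reached. Folding long paths onto a binary tree also comes from \cite{BBD}. The use of all $2^k$ neighborhoods on $k$ vertices to force an exponential red degree comes from Bonnet and D\'epr\'es \cite{BD}. The new ingredients are gates that remain sound against exponentially wider sequences, and a circuit problem that stays hard with such gates.

Section \ref{sec:def} fixes the notation, and Section \ref{sec:seidel} relates twin-width to Seidel minors. Section \ref{sec:circ} proves the hardness of the circuit problem. Section \ref{sec:red} turns circuits into graphs and contains the main theorem. Section \ref{sec:tour} extends it to ordered graphs and tournaments.

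\section{Definitions and notations}\label{sec:def}

Graphs are finite and simple, logarithms are in base $2$, and $[g]=\{1,\dots,g\}$. An \emph{ordered graph} is a graph with a linear order on its vertices.

Let $x,y$ be distinct vertices. In a graph, the \emph{type} of $(x,y)$ says whether $xy$ is an edge. In an ordered graph it also says whether $x<y$. In a tournament it gives the direction of the arc. A third vertex $z$ \emph{separates} $x$ and $y$ if $(x,z)$ and $(y,z)$ have different types.

\begin{definition}[Twin-width \cite{BKTW}]
Two distinct parts $P,Q$ of a vertex partition are \emph{red} to each other if $P\times Q$ contains pairs of different types. The \emph{red degree} of a part is the number of parts red to it.

A \emph{contraction sequence} $\mathcal P_0,\dots,\mathcal P_{n-1}$ starts from the partition into singletons and merges two parts at each step. Its \emph{width} is the largest red degree that occurs. The \emph{twin-width}, denoted $\tww$, is the least width of a contraction sequence.
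\end{definition}

Twin-width does not increase under vertex deletion. All our lower bounds come from the following observation.

\begin{rem}\label{rem:sep}
Consider a partition with red degrees at most $K$, and let $x,y$ lie in one part $P$. Then the vertices separating $x$ and $y$ lie in at most $K+1$ parts, namely $P$ and the parts red to $P$.
\end{rem}

\section{Seidel minors and twin-width}\label{sec:seidel}

The \emph{Seidel complement} $G*v$ is obtained from $G$ by complementing all pairs between $N(v)$ and $V\setminus(N(v)\cup\{v\})$. A \emph{Seidel minor} is obtained by such operations and by vertex deletions \cite{Limouzy}. \emph{Switching} a set $X$ complements all pairs between $X$ and $V\setminus X$. The next proposition uses a standard refinement argument.

\begin{proposition}\label{prop:seidel}
If $H$ is a Seidel minor of $G$, then $\tww(H)\leqslant 2\tww(G)+2$.
\end{proposition}

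\begin{proof}
Let $G^+$ be $G$ with an additional isolated vertex $\infty$. Switching $N(v)$ in $G^+$ isolates $v$ and gives $\infty$ the neighborhood $N(v)$. The result is isomorphic to $(G*v)^+$. By induction, $H^+$ is isomorphic to an induced subgraph of a graph $G'$ obtained from $G^+$ by switching one set $X$.

Take a contraction sequence of $G^+$ of width $d=\tww(G)$. Cut each part into its pieces inside and outside $X$, and replace each merge by at most two merges of pieces. At any moment every part consists of at most two pieces, except for one part that may consist of three. Pieces of two parts that are not red in $G^+$ are not red in $G'$. So the red degrees in $G'$ are at most $2d+2$.
\end{proof}

Let $\stw(G)$ be the largest twin-width of a Seidel minor of $G$. This parameter is invariant under Seidel complementation and monotone under Seidel minors, and
\[
\tww(G)\leqslant\stw(G)\leqslant 2\tww(G)+2 .
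\]

\section{Circuits with soft gates}\label{sec:circ}

\begin{definition}[$k$-circuit]
Let $k\geqslant2$. A \emph{$k$-circuit} is an acyclic digraph with three kinds of nodes:
\begin{itemize}
\item \emph{inputs}, which have no predecessor and are partitioned into \emph{banks};
\item \emph{AND gates}, which have any number of predecessors;
\item \emph{soft gates}, which have exactly $k$ predecessors.
\end{itemize}
One gate is the \emph{output}. An AND gate with exactly one predecessor is a \emph{copy}.
\end{definition}

\begin{definition}[Strong and weak sets]
Let $T$ be a set of nodes that contains the output, and all predecessors of each AND gate in $T$. It is \emph{strong} if every soft gate in $T$ has at least $k-1$ predecessors in $T$. It is \emph{weak} if every soft gate in $T$ has at least one predecessor in $T$.

The \emph{load} of $T$ is the maximum of $|T\cap B|$ over the banks $B$. We write $\lambda_s$ and $\lambda_w$ for the least load of a strong set and of a weak set.
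\end{definition}

We use the PCP theorem in the following form. A \emph{binary constraint system} over $\Sigma$ has variables with values in $\Sigma$. Each constraint prescribes the allowed pairs of values for two distinct variables.

\begin{theorem}[\cite{ALMSS,Raz}]\label{th:pcp}
For every $\delta>0$ there is a finite set $\Sigma$ such that it is NP-hard to distinguish satisfiable binary constraint systems over $\Sigma$ from those in which every assignment satisfies at most a $\delta$ fraction of the constraints.
\end{theorem}

In the next proof a soft gate forces a weak set to rule out one of $k$ values. A similar elimination step is used in the study of membership comparable sets \cite{Ogihara}.

\begin{proposition}\label{prop:circ}
Fix $k\geqslant2$. For $k$-circuits whose banks have size $2^k$, it is NP-hard to distinguish $\lambda_s\leqslant1$ from $\lambda_w=2^k$.
\end{proposition}

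\begin{proof}
Take an instance given by Theorem \ref{th:pcp} with $\delta=1/k^2$. A \emph{pattern} is a sequence
\[
p=\big((x_1,L_1),\dots,(x_t,L_t)\big),\qquad 0\leqslant t\leqslant k,
\]
where the $x_i$ are variables, not necessarily distinct, and the \emph{lists} $L_i$ are nonempty subsets of $\Sigma$. An assignment \emph{fits} $p$ if it gives each $x_i$ a value in $L_i$. Two patterns \emph{conflict} if they contain entries $(x,L)$ and $(y,L')$ respectively, and some constraint on $x,y$ allows no pair of $L\times L'$.

For each pattern $p$ create an AND gate $\langle p\rangle$. The gate of the empty pattern is the output. Predecessors are assigned as follows.
\begin{enumerate}
\item If $t<k$, then $\langle p,(x,\Sigma)\rangle$ is a predecessor of $\langle p\rangle$ for every variable $x$.
\item If $t\geqslant1$ and $|L_t|\geqslant k$, fix $k$ distinct values in $L_t$. Deleting one of them from $L_t$ gives $k$ patterns. Their gates are the predecessors of a new soft gate, which is a predecessor of $\langle p\rangle$.
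\item For every sequence $p_1,\dots,p_{2^k}$ of pairwise conflicting patterns, create a bank of $2^k$ new inputs. Its $i$th input is a predecessor of $\langle p_i\rangle$.
\end{enumerate}
Going backwards along arcs, either the pattern gets longer or its last list gets shorter. So the digraph is acyclic. Its size is polynomial, since $k$ and $\Sigma$ are fixed.

Suppose that an assignment $w$ satisfies all constraints. Let $T$ consist of the gates $\langle p\rangle$ such that $w$ fits $p$, together with the soft gates and inputs that precede them. In (2), at most one of the $k$ deletions removes $w(x_t)$. Hence $T$ is strong. Since $w$ cannot fit two conflicting patterns, the load of $T$ is at most $1$.

Suppose now that every assignment satisfies at most a $1/k^2$ fraction of the constraints. Let $T$ be weak, and call $p$ \emph{live} if $\langle p\rangle\in T$. Let $p$ be live and of length less than $k$. By (1) and repeated use of (2), every variable $x$ has a list $L_x$ of size at most $k-1$ such that $p,(x,L_x)$ is live.

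Some constraint, on variables $x,y$ say, allows no pair of $L_x\times L_y$. Otherwise, independent uniform values from the lists would satisfy each constraint with probability at least $1/(k-1)^2$. So $p$ has two conflicting live extensions, each longer by one entry.

Conflicts are inherited by extensions. Starting from the empty pattern, $k$ rounds therefore give $2^k$ pairwise conflicting live patterns. By (3), $T$ contains a whole bank.
\end{proof}

\section{From circuits to graphs}\label{sec:red}

Let $b\geqslant1$ be an integer, and put $g=kb$ and $M=2^g$. Consider a $k$-circuit whose banks have size at most $M$. We construct a bipartite graph $G$, in time polynomial in $M$ and in the size of the circuit, such that
\begin{equation}\label{eq:main}
\frac{\lambda_w}{g}-1\ \leqslant\ \tww(G)\ \leqslant\ 3g+3\cdot2^b+\lambda_s+2 .
\end{equation}

\subsection{The construction}

We first prepare the circuit. For each bank, add a copy whose predecessor is the output. This gate is the \emph{lock} of the bank, and it has no successor. By inserting trees of AND gates and trees of copies, arrange that:
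\begin{itemize}
\item every AND gate has at most two predecessors;
\item every node has at most two successors;
\item every input has exactly one successor, which is a copy.
\end{itemize}
The nodes present at this point are called \emph{principal}.

Let $\mathcal B$ be a complete binary tree with enough leaves for the following placement, and of least possible height $h\geqslant1$. Each bank gets its own leaf, on which we place its inputs and its lock. Every other principal gate is placed on a leaf of its own.

Replace each arc $uv$ by a directed path with $2h$ arcs, called a \emph{wire}. Its internal nodes are new copies. Place them along the walk of $\mathcal B$ that goes from the leaf of $u$ up to the root, and then down to the leaf of $v$.

These changes preserve $\lambda_s$ and $\lambda_w$. Indeed, a strong or weak set of the new circuit restricts to one of the old circuit. Conversely, it is extended by repeatedly adding each new gate all of whose predecessors are present. In particular, some strong set of load $\lambda_s$ contains all the locks.

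We now define $G$. Each node $v$ gets $g$ disjoint sets $S_v^1,\dots,S_v^g$ of $M$ vertices each, called its \emph{groups}. Their union is $S_v$. Each bank $B$ gets $g$ vertices $r_B^1,\dots,r_B^g$, called its \emph{counters}, which are placed on the leaf of $B$.

Each node has at most two \emph{ports}. A port is a sequence $(I_1,\dots,I_g)$ of disjoint vertex sets.
\begin{itemize}
\item An AND gate has the port $(S_u^1,\dots,S_u^g)$ for each predecessor $u$.
\item A soft gate has one port, made of the first $b$ groups of each of its $k$ predecessors.
\item An input of $B$ has the port $(\{r_B^1\},\dots,\{r_B^g\})$.
\end{itemize}
For every $s\in S_v$, every port $(I_1,\dots,I_g)$ of $v$ and every $J\subseteq[g]$, add a vertex adjacent to
\[
\{s\}\cup\bigcup_{j\in J}I_j .
\]
This vertex is a \emph{probe} of $s$, and also of $v$.

Finally, give the inputs of each bank distinct \emph{addresses} $A\subseteq[g]$. If an input has address $A$ and its bank has lock $\rho$, join every probe of that input to all of $\bigcup_{j\in A}S_\rho^j$.

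There are no other edges. The graph is bipartite, with the probes on one side. The \emph{block} of $v$ consists of $S_v$ and the probes of $v$. It has at most $gM+2gM^2$ vertices and is placed with $v$. Every edge of $G$ joins vertices placed on equal or adjacent vertices of $\mathcal B$.

\subsection{The lower bound}

Only three properties of $G$ are needed.
\begin{enumerate}
\item[(S1)] Every probe of $s\in S_v$ separates $s$ from every other vertex of $S_v$.
\item[(S2)] Two probes of $s$ for the same port are separated by all vertices of some set of that port.
\item[(S3)] Two probes of different inputs of a bank are separated by all vertices of some group of its lock.
\end{enumerate}

\begin{proposition}\label{prop:lower}
If $G$ has a contraction sequence of width $K$, then $\lambda_w\leqslant g(K+1)$.
\end{proposition}

\begin{proof}
If $K\geqslant M-2$, then $\lambda_w\leqslant M\leqslant g(K+1)$. So assume that $K\leqslant M-3$.

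A node $v$ is \emph{open at time $i$} if two vertices of $S_v$ lie in one part of $\mathcal P_i$. No node is open at time $0$, and an open node stays open. Since a group has $M>K+1$ vertices, Remark \ref{rem:sep} gives the following.
\begin{itemize}
\item[$(*)$] If two vertices in one part of $\mathcal P_i$ are separated by all vertices of a group of $u$, then $u$ is open at time $i$.
\end{itemize}

Suppose that $v$ is open at time $i$, with $s,s'\in S_v$ in one part, and fix a port of $v$. By (S1) and Remark \ref{rem:sep}, the $M$ probes of $s$ for this port lie in at most $K+1$ parts of $\mathcal P_i$. They thus lie in at most $K+2<M$ parts of $\mathcal P_{i-1}$. So two of them share a part of $\mathcal P_{i-1}$.

If $v$ is a gate, (S2) and $(*)$ show that a predecessor contributing to this port is open at time $i-1$. Consequently, all predecessors of an AND gate open strictly before it does. At least one predecessor of a soft gate opens strictly before it does.

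Let $t$ be the first time at which the output is open, and let $T$ be the set of nodes open at time $t$. We have just seen that $T$ is weak. Each lock is reached from the output by a path of copies, so no lock belongs to $T$.

Fix a bank $B$. For every $v\in T\cap B$, the argument above gives a part $P_v$ of $\mathcal P_t$ containing two probes of $v$ that are separated by a counter of $B$. The parts $P_v$ are distinct: otherwise (S3) and $(*)$ would show that the lock of $B$ is open at time $t$.

Each $P_v$ is equal or red to a part containing one of the $g$ counters of $B$. There are at most $g(K+1)$ such parts. Hence $|T\cap B|\leqslant g(K+1)$.
\end{proof}

\subsection{The upper bound}

The contraction sequence is built from two operations.

\medskip\noindent
\textbf{Collapsing a node.}
A node $v$ is \emph{ready} if all its predecessors are collapsed, or if it is a soft gate with exactly one uncollapsed predecessor $u$. In the second case, split the probes of $v$ into $2^b$ classes according to their neighborhoods in $S_u$. In the first case they form a single class.

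To collapse a ready node $v$, process the vertices $s\in S_v$ one at a time, group after group. First merge each probe of $s$, one at a time, with the previously processed probes of its class. Then merge $s$ with the previously processed vertices of its group.

The processed probes of one class form a \emph{bin}. A collapsed node consists of $g$ groups and at most $2^b$ bins. Inputs and copies have a single bin.

\medskip\noindent
\textbf{Storing a node.}
This applies to an input or to an internal node of a wire, once the node, its predecessors and its successors are collapsed. Merge its $g+1$ parts into one. Then merge the result with the union of the blocks already stored at the same vertex of $\mathcal B$. This union is the \emph{store} of that vertex.

\begin{proposition}\label{prop:upper}
$\tww(G)\leqslant 3g+3\cdot2^b+\lambda_s+2$.
\end{proposition}

\begin{proof}
Let $T$ be a strong set of load $\lambda_s$ that contains all the locks. Fix an order of the inputs and an order of the wires, independently of $T$. Proceed in six stages.
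\begin{enumerate}
\item Collapse the nodes of $T$ in a topological order. Each is ready in its turn, because $T$ is strong. All locks are now collapsed.
\item For each input $u$ in turn, collapse the nodes of its wire that are not yet collapsed, both ends included. This is possible because all of them except $u$ are copies. Then store $u$ and the internal nodes of its wire, in their order along the wire.
\item Collapse all remaining nodes in a topological order.
\item For each remaining wire in turn, store its internal nodes in their order along the wire.
\item At each leaf of $\mathcal B$, merge all the parts placed there.
\item Go through the non-root vertices of $\mathcal B$ in postorder, merging the part at each vertex into the part at its parent. If one of the two is empty, simply place their union at the parent.
\end{enumerate}
We first bound the red degree of every kind of part during Stages 1--4.

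\smallskip
\emph{An unprocessed probe of $s$} has red degree $0$. Indeed, $s$ is still a singleton. The rest of its neighborhood is a union of counters and of whole groups, and the nodes owning these groups have not begun to be stored. So its neighborhood is a union of parts.

\smallskip
\emph{A bin of $v$, before $v$ is stored,} has neighbors in at most $g+1$ parts of $S_v$: the processed portion of each group, and the vertex being processed.

The ports of $v$ comprise at most $2g$ sets. Such a set lies within one part, unless it belongs to a predecessor whose collapse is not finished. In that case the bin is not red to any part of the set, by the choice of the classes.

If $v$ is an input, all its probes have the same neighborhood in the lock, and this is a union of groups. So the bin is not red to any part of the lock. Its red degree is at most $3g+1$.

\smallskip
\emph{A part inside a group of $u$, before $u$ is stored,} is not red to any unprocessed probe. If $u$ is not a lock, it can only be red to parts containing a bin of $u$ or of a successor of $u$. There are at most $3\cdot2^b$ of these. If $u$ is a lock, there are only three candidates: the bin of $u$, the store of its leaf, and the part containing the bin of the input being stored.

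\smallskip
\emph{A counter of $B$} can only be red to the bins of the inputs in $T\cap B$, to the part containing the bin of the current input of Stage 2, and to the store of its leaf. Its red degree is at most $\lambda_s+2$.

\smallskip
\emph{A part of the node being stored} has neighbors in at most $g$ other parts of that node, and in at most $2^b$ bins of its successor. Its other neighbors lie in its port and, for an input, in the groups of the collapsed lock. These occupy at most $2g$ parts. The total is at most $3g+2^b$.

\smallskip
\emph{The store at a vertex $x$ of $\mathcal B$} has all its neighbors among counters and collapsed nodes. Wires are stored one at a time and in order. So these neighbors lie in:
\begin{itemize}
\item the at most three stores adjacent to $x$ in $\mathcal B$;
\item the first unstored internal node of the current wire, which has at most $g+1$ parts;
\item the at most two principal gates placed on children of $x$ or, if $x$ is a leaf, the counters and the groups of the lock placed on $x$.
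\end{itemize}
The last item accounts for at most $2(g+2^b)$ parts. The total is at most $3g+2\cdot2^b+4$.

\smallskip
At the start of Stage 5, a leaf carries at most $\max(g+2^b,\,2g+2)$ parts. They have neighbors only in one another and in the store of the parent. During this stage, the number of parts containing a neighbor of a store at an internal vertex does not increase. In Stage 6 the parts are placed on distinct vertices of a subtree of $\mathcal B$, and each has neighbors in at most three other parts.

All these bounds are at most $3g+3\cdot2^b+\lambda_s+2$.
\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} prove \eqref{eq:main}.

\subsection{Main Theorem}

\begin{theorem}[Main Theorem]\label{th:main}
For every fixed $k\geqslant9$, it is NP-hard to distinguish bipartite graphs of twin-width at most $3k+9$ from bipartite graphs of twin-width at least $2^k/k-1$.

In particular, for every sufficiently large fixed $d$, it is NP-hard to distinguish $\tww(G)\leqslant d$ from $\tww(G)>2^{d/4}$.
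\end{theorem}

\begin{proof}
Apply the construction with $b=1$, so that $g=k$, to the circuits of Proposition \ref{prop:circ}. By \eqref{eq:main}, $\lambda_s\leqslant1$ gives $\tww(G)\leqslant3k+9$, and $\lambda_w=2^k$ gives $\tww(G)\geqslant2^k/k-1$. For the second statement take $k=\lfloor(d-9)/3\rfloor$.
\end{proof}

\begin{corollary}
Assume $\mathrm P\neq\mathrm{NP}$, and let $f(d)=2^{o(d)}$. No algorithm that is polynomial for each fixed $d$ can, given $G$ and $d$, always report a true statement among ``$\tww(G)>d$'' and ``$\tww(G)\leqslant f(d)$''. The same holds for $\stw$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} with $k$ large. For $\tww$ take $d=3k+9$. For $\stw$ take $d=6k+20$ and use Proposition \ref{prop:seidel}.
\end{proof}

Another choice of parameters bounds the ratio in terms of the number of vertices. A \emph{monotone formula} is built from variables by conjunctions and disjunctions. Let $\mu$ denote the least number of true variables in a satisfying assignment.

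\begin{theorem}[Dinur and Safra \cite{DS}]\label{th:ds}
For every $\varepsilon>0$, it is NP-hard to approximate $\mu$ within a factor $2^{\log^{1-\varepsilon}m}$ on monotone formulas of size $m$.
\end{theorem}

\begin{theorem}\label{th:ratio}
For every $\varepsilon>0$, it is NP-hard to approximate the twin-width of $n$-vertex bipartite graphs within a factor $2^{\log^{1-\varepsilon}n}$.
\end{theorem}

\begin{proof}
We may assume that $\varepsilon<1$. Take a monotone formula of size $m$ with $N\geqslant2$ variables, and make its disjunctions binary. Turn them into soft gates with $k=2$, inserting copies if needed to keep the two predecessors distinct. Turn each variable into an AND gate fed by $N$ inputs of its own, and put all $N^2$ inputs in one bank.

For $k=2$, strong and weak sets coincide, and a soft gate is an ordinary disjunction. Thus $\lambda_s=\lambda_w=\mu N$.

Apply the construction with $b=\lceil\log N\rceil$. Then $N^2\leqslant M\leqslant4N^2$, so $G$ has $n=m^{O(1)}$ vertices. By \eqref{eq:main},
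\[
\frac{\mu N}{2b}\ \leqslant\ \tww(G)+1\ \leqslant\ 6b+6N+\mu N+3\ \leqslant\ 16\mu N .
\]
An approximation of $\tww(G)$ within $2^{\log^{1-\varepsilon}n}$ therefore approximates $\mu$ within $32b\cdot2^{\log^{1-\varepsilon}n}$. For large $m$ this is less than $2^{\log^{1-\varepsilon/2}m}$, and Theorem \ref{th:ds} applies.
\end{proof}

\section{Ordered graphs and tournaments}\label{sec:tour}

One might expect the whole difficulty of twin-width to lie in finding a suitable vertex order. We show that the exponential loss persists when the order is given.

\begin{theorem}\label{th:tour}
Theorems \ref{th:main} and \ref{th:ratio} also hold for ordered graphs and for tournaments.
\end{theorem}

\begin{proof}
We order $V(G)$ as follows. List the vertices of $\mathcal B$ in preorder. At an internal vertex, list the blocks placed there in the order in which they are stored. At the leaf of a bank, list the block of the lock, then the counters, then the blocks of the inputs in the order in which they are stored. Any other leaf carries at most one block. Inside the block of $v$, list $S_v$ and then the probes, both in their order of processing.

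This order $<$ does not depend on the strong set $T$, and it is computed in polynomial time. Let $D$ be the tournament in which, for $x<y$, the arc goes from $y$ to $x$ if $xy\in E(G)$, and from $x$ to $y$ otherwise. It suffices to prove \eqref{eq:main} for $(G,<)$ and for $D$.

In each of (S1), (S2) and (S3), the two separated vertices lie on the same side of the separating vertex. So these three properties hold in $(G,<)$ and in $D$. The proof of Proposition \ref{prop:lower} applies unchanged.

For the upper bound, use the sequence of Proposition \ref{prop:upper}. Whenever the parts of a block or of a leaf are merged, first merge the bins of the gate, and then merge consecutive intervals. Every part is then an interval of $<$ at all times, except for the bins of a soft gate. The bins of one soft gate together form an interval.

Hence the order creates new red pairs only between bins of the same gate. The red degree of a bin becomes at most $3g+2^b$, so the upper bound holds for $(G,<)$. The type of a pair in $D$ is determined by its type in $(G,<)$. So the upper bound holds for $D$ as well.
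\end{proof}

Together with the algorithm of \cite{TWIV}, this determines the approximability of twin-width on ordered graphs, up to a polynomial in the exponent. Unless $\mathrm P=\mathrm{NP}$, the best width that can be guaranteed on inputs of twin-width at most $d$, in polynomial time for each fixed $d$, is $2^{d^{\Theta(1)}}$.

\section{Conclusion and Perspectives}

Twin-width behaves well under Seidel minors, but unless $\mathrm P=\mathrm{NP}$ it has no approximation comparable to that of rank-width. The loss is at least exponential for graphs, ordered graphs and tournaments.

We have not settled whether the twin-width of unordered graphs can be approximated within \emph{some} function of the optimum. Our construction cannot exclude this. Indeed $\lambda_s\leqslant2^g$, so by \eqref{eq:main} all its instances have twin-width $O(2^g)$. Is there a constant $d$ such that, for every $c>d$, it is NP-hard to distinguish twin-width at most $d$ from twin-width more than $c$?

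Two quantitative questions also remain. Can the ratio in Theorem \ref{th:ratio} be raised to $n^{\varepsilon}$? For ordered graphs, can width $2^{O(d)}$ be guaranteed in polynomial time for fixed $d$?

\end{document}
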